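\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{Resolution into localized structures for the focusing Logarithmic Non-Linear Schrödinger Equation}
\author{Claude}
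\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the large time behaviour of arbitrary finite energy solutions of the focusing logarithmic Schrödinger equation, in any dimension. Along a sequence of times, every solution decomposes in $L^2$, without radiation, into at most countably many \emph{localized structures}: uniformly recurrent solutions whose orbits are compact in the energy space up to translations. A similar decomposition holds at typical times, in $H^1$ on every cone, with structures which are compact most of the time and are located at $vt+o(t)$, where $v$ is their velocity. Up to time $T$, only $O((\ln\ln T)^2)$ dyadic time scales have to be discarded. This comes from an almost monotonicity formula for large data, based on entropy. We also construct multi-Gaussons with infinitely many components. For $d\ge2$, they realize all the velocity distributions that the energy allows.
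\end{abstract}

\section{Introduction}

\subsection{Setting}

This article deals with the large time behaviour of the solutions to
\begin{equation}\label{eq:nls}
i\,\partial_t u+\frac12\Delta u+\lambda u\ln|u|^2=0,\qquad x\in\R^d,\quad d\ge1,
\end{equation}
in the focusing case $\lambda>0$. The model is due to Bia{\l}ynicki-Birula and Mycielski \cite{BM}; see \cite{Carles} for a survey. When $\lambda<0$, Carles and Gallagher \cite{CG} found a universal dispersive behaviour, valid for large data. When $\lambda>0$, no solution disperses \cite{Caz83}, and the known asymptotic results concern special solutions. The ground state, or \emph{Gausson}, is orbitally stable \cite{Caz83,Ard}. Ferriere \cite{Fer} constructed solutions behaving like finite sums of Gaussons, or of Gaussian solutions, with distinct speeds, and Bensaid \cite{Ben1} extended the construction to perturbed nonlinearities.

The motivation given in \cite{Fer} is the \emph{Resolution Conjecture}, according to which every solution should eventually split into non-scattering structures and radiation. We prove this for \eqref{eq:nls} along a sequence of times and, with a weaker notion of structure, at typical times. No assumption is made on the dimension, or on the size, symmetry or decay of the data, beyond finite energy.

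\subsection{The Cauchy problem and the known structures}

The energy space $W=\{f\in H^1(\R^d),\ |f|^2\ln|f|^2\in L^1(\R^d)\}$ is a separable Banach space for the Orlicz type norm of \cite{Caz83}. The mass, momentum and energy are
\[
M(f)=\|f\|_{L^2}^2,\qquad \cJ(f)=\Im\int\overline f\,\nabla f,\qquad
E(f)=\frac12\|\nabla f\|_{L^2}^2-\lambda\int|f|^2(\ln|f|^2-1).
\]
We call $v(f)=\cJ(f)/M(f)$ the \emph{velocity} of $f\neq0$.

\begin{theorem}[\cite{CH}, see also {\cite[Theorem 9.3.4]{Caz03}}]\label{th:cauchy}
For every $f\in W$, \eqref{eq:nls} has a unique solution $t\mapsto\Phi_tf$ in $\mathcal C_b(\R,W)$ with initial data $f$. It conserves $M$, $\cJ$ and $E$, and $\|\Phi_tf-\Phi_tg\|_{L^2}\le e^{2\lambda|t|}\|f-g\|_{L^2}$ for all $f,g\in W$.
\end{theorem}

The word \emph{solution} will always refer to this class. Set $m_*=e^d(\pi/2\lambda)^{d/2}$. Up to a constant phase, the Gausson with mass $m$, velocity $v$ and initial position $x_0$ is
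\begin{equation}\label{eq:gausson}
G_{m,v,x_0}(t,x)=\sqrt{\frac m{m_*}}\,\exp\Big[i\Big(v\cdot x-\frac{|v|^2}2t+\lambda t\ln\frac m{m_*}\Big)+\frac d2-\lambda|x-x_0-vt|^2\Big].
\end{equation}
The logarithmic Sobolev inequality \cite[Theorem 8.14]{LL}, applied to $e^{-iv(f)\cdot x}f$, reads
\begin{equation}\label{eq:lsi}
E(f)\ge e(M(f))+\frac12M(f)|v(f)|^2,\qquad e(m)=\lambda m\Big(1+\ln\frac{m_*}m\Big),
\end{equation}
and Gaussons achieve equality.

Gaussons are far from being the only non-scattering solutions. There are Gaussian breathers \cite{BM,Fer0}, infinitely many excited states in higher dimension \cite{DMS}, and tensor products of such solutions. For this reason, the structures in our results are defined by their dynamics.

\subsection{Main results}

\subsubsection{Resolution into localized structures}

The Resolution Conjecture is known for several integrable models (see e.g. \cite{BJM,GGM}). For bounded solutions of the energy-critical wave equation, it was proved in the radial case in \cite{DKM13}, and along a sequence of times without symmetry in \cite{DJKM}. For non-integrable Schrödinger equations, the results closest to ours concern $H^1$-bounded or $\dot H^1$-bounded solutions with a power nonlinearity. Tao \cite{Tao} showed that, for $d\ge5$ and intercritical powers, the non-radiative part approaches a set of finite sums of translates of elements of a compact set. Duyckaerts, Kenig and Merle \cite{DKM15} showed that a non-scattering solution has, along some sequence of times, a weak limit with the compactness property. See also \cite{Cha} for a statistical version, and \cite{Jia,HJW} for scattering away from finitely many rays. These works do not apply to \eqref{eq:nls}, for which small amplitudes are not a perturbative regime.

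\begin{defi}\label{def:res}
Let $t_n\to+\infty$. A solution $u$ \emph{resolves along $(t_n)$} into a finite or countable family $(U_j)_{j\ge1}$ of non-zero solutions if there are centres $x_{j,n}\in\R^d$, with $|x_{j,n}-x_{k,n}|\to\infty$ for $j\ne k$, such that
\[
r_n^N(s)=u(t_n+s)-\sum_{j\le N}U_j(s,\cdot-x_{j,n})
\]
satisfies $\displaystyle\lim_{N\to\infty}\limsup_{n\to\infty}\sup_{|s|\le S}\|r_n^N(s)\|_{L^2}=0$ for every $S>0$.
\end{defi}

This definition leaves no room for a radiative term, and none is needed.

\begin{prop}[Absence of radiation]\label{prop:norad}
Let $u\ne0$ be a solution. Every sequence $t_n\to+\infty$ has a subsequence along which $u$ resolves. In any resolution, $m_j=M(U_j)$ and $v_j=v(U_j)$ satisfy
\begin{equation}\label{eq:budget}
\sum_jm_j=M(u),\quad\sum_jm_jv_j=\cJ(u),\quad
\sum_j\Big(e(m_j)+\frac12m_j|v_j|^2\Big)\le\sum_jE(U_j)\le E(u).
\end{equation}
\end{prop}

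This elementary fact gives no information on the $U_j$, which might themselves break up or describe collisions. Our purpose is to rule this out.

\begin{defi}\label{def:loc}
A non-zero solution $U$ is a \emph{localized structure} if:
\begin{itemize}
\item[(L1)] there is a compact set $\mathcal C\subset W$ which contains a translate of $U(s)$ for every $s\in\R$;
\item[(L2)] for every $\eps>0$, every long enough interval of $\R$ contains a time $s$ such that $\inf_y\|U(s,\cdot+y)-U(0)\|_{L^2}<\eps$.
\end{itemize}
It is a \emph{statistically localized structure} if:
\begin{itemize}
\item[(S1)] for every $\eps>0$, there is a compact set $\mathcal C\subset W$ such that
\[
\liminf_{S\to\infty}\frac1{2S}\big|\{s\in[-S,S],\ \mathcal C\text{ contains a translate of }U(s)\}\big|\ge1-\eps;
\]
\item[(S2)] $\inf_y\|U(s,\cdot+y)-U(0)\|_W$ has lower limit $0$ as $s\to+\infty$ and as $s\to-\infty$.
\end{itemize}
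\end{defi}

Gaussons, excited states and breathers are localized structures. Property (S1) is a nonlinear version of Ruelle's characterization of bound states \cite{Ruelle}. It fails for multi-Gaussons.

\begin{theorem}[Resolution into localized structures]\label{th:A}
Let $\lambda>0$ and $d\ge1$.
\begin{enumerate}
\item[(i)] Every non-zero solution to \eqref{eq:nls} resolves into localized structures along some sequence $t_n\to+\infty$.
\item[(ii)] For all $L,\eps>0$, there is $S>0$ with the following property. If $\|u(0)\|_W\le L$, then every time interval of length $S$ contains a time $t$ such that
\[
\sup_{|s|\le1/\eps}\Big\|u(t+s)-\sum_{j=1}^NU_j(s,\cdot-x_j)\Big\|_{L^2}\le\eps
\]
for some $N\ge0$, some localized structures $U_j$, and some points $x_j$ at mutual distances at least $1/\eps$.
\end{enumerate}
\end{theorem}

\subsubsection{Resolution at typical times}

Theorem \ref{th:A} selects special times and does not locate the structures. The next result shows that, at most times, every solution looks like a multi-soliton launched from the origin. For $t\ge1$, the \emph{velocity distribution} $\mu_t$ is the image of $|u(t,x)|^2\dd x$ under $x\mapsto x/t$.

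\begin{theorem}[Resolution at typical times]\label{th:B}
Let $\lambda>0$, $d\ge1$ and let $u\neq0$ be a solution to \eqref{eq:nls}. There is a set $\mathcal E\subset\mathbb N$ of exceptional scales such that
\[
\#(\mathcal E\cap[0,n])\le C_0(\ln n)^2\quad\text{for all }n\ge2,
\]
where $C_0$ depends only on $d$, $\lambda$ and a bound for $\|u(0)\|_W$, and such that the following holds. Every increasing sequence in $\mathbb N\setminus\mathcal E$ has a subsequence $(k_n)$ for which there exist a measure $\mu$ on $\R^d$ and random times $t_n$, with law $\dd t/(t\ln2)$ on $I_n=[2^{k_n},2^{k_n+1}]$, satisfying:
\begin{enumerate}
\item[(i)] $\mu_t\to\mu$ narrowly as $n\to\infty$, uniformly for $t\in I_n$;
\item[(ii)] almost surely, $u$ resolves along $(t_n)$ into statistically localized structures $U_j$;
\item[(iii)] almost surely, $x_{j,n}/t_n\to v(U_j)$ for all $j$, and $\mu=\sum_jM(U_j)\,\delta_{v(U_j)}$;
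\item[(iv)] almost surely, $\displaystyle\lim_{N\to\infty}\limsup_{n\to\infty}\|r_n^N(0)\|_{H^1(|x|<Rt_n)}=0$ for every $R>0$.
\end{enumerate}
\end{theorem}

Thus, among the $\log_2T$ dyadic intervals in $[1,T]$, only $O((\ln\ln T)^2)$ are discarded. In the other ones the velocity distribution is asymptotically frozen, and structures at distance $o(t)$ from each other have the same velocity. Almost any outcome provides a deterministic sequence of times with the properties in (ii)--(iv).

\begin{rem}
These theorems do not settle the strongest form of the conjecture. We do not classify the structures, and we do not prove that $\mu_t$ converges as $t\to\infty$. The error in our monotonicity formula just fails to be summable over dyadic scales, and its order cannot be improved on bounded subsets of $W$ (Remark \ref{rem:sharp}).
\end{rem}

\subsubsection{Infinite multi-Gaussons}

Infinitely many structures may really occur, and the energy inequality in \eqref{eq:budget} is optimal.

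\begin{theorem}[Infinite multi-Gaussons]\label{th:C}
Let $m_j>0$ and pairwise distinct $v_j\in\R^d$ form a finite or countable family such that
\begin{equation}\label{eq:adm}
\sum_jm_j\big(1+|v_j|^2+|\ln m_j|\big)<\infty.
\end{equation}
If $d=1$, assume that $(v_j)$ is monotone. Then there exist points $x_j$ and a solution $u$ such that
\[
\Big\|u(t)-\sum_jG_{m_j,v_j,x_j}(t)\Big\|_{L^2}\le Ce^{-3\lambda t}\quad\text{for }t\ge0,\qquad
E(u)=\sum_j\Big(e(m_j)+\frac12m_j|v_j|^2\Big).
\]
In particular, $\mu_t\to\sum_jm_j\delta_{v_j}$ as $t\to+\infty$.
\end{theorem}

\begin{rem}
By \eqref{eq:budget} and the subadditivity of $e$, the atoms of any measure $\mu$ from Theorem \ref{th:B} satisfy \eqref{eq:adm}. For $d\ge2$, these measures are therefore \emph{exactly} the non-zero purely atomic measures with finite mass, second moment and entropy.
\end{rem}

\subsection{Scheme of the proof and outline}

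The energy bounds the entropy of the distribution of mass among unit cubes. In Section \ref{sec:dec}, we deduce that the concentration-compactness decomposition \cite{Lions} has no remainder. We encode it by the law of the solution seen from a random point, in the spirit of \cite{BS,MV}. Theorem \ref{th:A} is proved in Section \ref{sec:A} by choosing the most fragmented limit, a minimality argument inspired by \cite{DKM15}, and then a minimal set in the sense of Birkhoff.

Theorem \ref{th:B} rests on the virial identity with the convex weight $(t^2+|x|^2)^{1/2}$. Its nonlinear term has the wrong sign and is linear in $|u|^2$, so it is not small even where $u$ is small. In Section \ref{sec:mono}, we replace the weight by a smoothed maximum of its tangent planes, optimized at each time. Flattening a convex function by means of a maximum is Graf's idea in $N$-body scattering \cite{Graf}, and the optimal value is a rate-distortion functional \cite{Berger}. The new point is that the nonlinear term is bounded by the increment of this functional between two consecutive dyadic resolutions. These increments add up to at most the entropy, so an average over resolutions gains a factor $1/\ln t$. Convex weights and limiting distributions of $x/t$ are also used for power nonlinearities in \cite{Jia}.

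In Section \ref{sec:B}, time averages produce an invariant measure on the profiles. An interaction virial identity, of the type introduced in \cite{CKSTT}, then turns the monotonicity formula into Theorem \ref{th:B}. Section \ref{sec:C} proves Theorem \ref{th:C} by the backward $L^2$ method of \cite{Fer}.

\subsection*{Notation}

Constants $C$ may depend on $d$, $\lambda$ and fixed cut-off functions. Constants $C_0$ may also depend on the bound in $W$ under consideration. We write $\tau_xf=f(\cdot+x)$, $\langle y\rangle=(1+|y|^2)^{1/2}$, $\ln_\pm=\max(\pm\ln,0)$, $F(z)=z\ln|z|^2$ and $A:B=\Tr(AB)$. For a solution $u$, we set $\rho=|u|^2$ and $J=\Im(\overline u\nabla u)$. Narrow convergence of measures means convergence against bounded continuous functions.

\section{Decomposition of bounded sequences}\label{sec:dec}

\subsection{Energy and local conservation laws}

Let $q=2+\frac2d$ and $\beta(r)=r^2(1+\ln_-r^2)$. Then $E=E_+-E_-$, where
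\[
E_+(f)=\frac12\|\nabla f\|_{L^2}^2+\lambda\int\beta(|f|),\qquad E_-(f)=\lambda\int|f|^2\ln_+|f|^2.
\]
The function $\beta$ is increasing, satisfies $\beta(2r)\le4\beta(r)$, and is comparable to the Young function of \cite{Caz83}. Hence a subset of $W$ is bounded if and only if $E_+$ is bounded on it, and $f_n\to f$ in $W$ if and only if $E_+(f_n-f)\to0$. The sets $\{E_+\le L\}$ are compact in $L^2_\loc$, by Rellich's theorem and Fatou's lemma. The Gagliardo--Nirenberg inequality gives
\[
E_-(f)\le C\|f\|_{L^q}^q\le C\|\nabla f\|_{L^2}\|f\|_{L^2}^{1+2/d}.
\]
So a set is bounded in $W$ as soon as $M$ and $E$ are bounded on it. In particular, the union of the orbits issued from a bounded set is bounded.

\begin{lem}\label{lem:Wconv}
Let $(f_n)$ be bounded in $W$, with $f_n\to f$ in $L^2$. Then $E(f)\le\liminf E(f_n)$. If $E(f_n)\to E(f)$, then $f_n\to f$ in $W$.
\end{lem}

\begin{proof}
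By interpolation $f_n\to f$ in $L^q$, so $E_-(f_n)\to E_-(f)$. Both terms of $E_+$ are lower semi-continuous, which gives the first claim. If the energies converge, so does each of these terms, and $\nabla f_n\to\nabla f$ in $L^2$. Finally, $\beta(|f_n-f|)\le4\beta(|f_n|)+4\beta(|f|)$. The generalized dominated convergence theorem, applied to subsequences converging almost everywhere, yields $\int\beta(|f_n-f|)\to0$.
\end{proof}

The following identities are justified in Appendix \ref{app}.

\begin{lem}\label{lem:laws}
Any solution $u$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:laws}
\partial_t\rho+\dv J=0,\qquad
\partial_tJ+\dv\Re(\nabla u\otimes\nabla\overline u)=\lambda\nabla\rho+\frac14\nabla\Delta\rho.
\end{equation}
The difference $w$ of two solutions satisfies $\big|\partial_t|w|^2+\dv\Im(\overline w\nabla w)\big|\le4\lambda|w|^2$.
\end{lem}

All the densities in \eqref{eq:laws} belong to $\mathcal C(\R,L^1)$. We may thus test these identities against smooth functions which are bounded together with their derivatives. A first consequence is the local continuity of the flow (compare \cite{Ben2}).

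\begin{lem}\label{lem:cont}
If $(f_n)$ is bounded in $W$ and $f_n\to f$ in $L^2_\loc$, then $\Phi_tf_n\to\Phi_tf$ in $L^2_\loc$, uniformly for bounded $t$.
\end{lem}

\begin{proof}
Let $w_n=\Phi_tf_n-\Phi_tf$, and let $0\le\chi\in\mathcal C_c^\infty$ equal $1$ on the unit ball. By Lemma \ref{lem:laws},
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\chi(x/R)|w_n|^2\Big|\le4\lambda\int\chi(x/R)|w_n|^2+\frac{C_0}R.
\]
Gronwall's lemma gives $\limsup_n\sup_{|t|\le S}\int_{|x|<R}|w_n|^2\le C_0Se^{4\lambda S}/R$. The left-hand side is non-decreasing in $R$, so it vanishes.
\end{proof}

\subsection{Entropy and profiles}

For $z\in\mathbb Z^d$, let $D_z=z+[0,1)^d$ and $p_z(f)=\int_{D_z}|f|^2$.

\begin{lem}[Entropy bound]\label{lem:ent}
For $f$ in a bounded subset of $W$, we have $\sum_zp_z(f)\,|\ln p_z(f)|\le C_0$.
\end{lem}

\begin{proof}
The terms with $p_z>1$ add up to at most $M(f)^2$. If $0<p_z\le1$, Jensen's inequality for the probability measure $|f|^2\dd x/p_z$ on $D_z$, followed by Sobolev's inequality, gives
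\[
\int_{D_z}|f|^2\ln\frac{|f|^2}{p_z}\le(d+1)\,p_z\ln\frac{\|f\|_{L^q(D_z)}^2}{p_z}\le C\|f\|_{H^1(D_z)}^2.
\]
Hence $p_z|\ln p_z|\le C\|f\|_{H^1(D_z)}^2+\int_{D_z}|f|^2\ln_-|f|^2$. We sum over $z$.
\end{proof}

We say that a bounded sequence $(f_n)$ of $W$ \emph{splits} into a finite or countable (possibly empty) family $(\phi_j)$ of non-zero functions, with centres $x_{j,n}$, if
\[
|x_{j,n}-x_{k,n}|\to\infty\ \ (j\ne k),\qquad\tau_{x_{j,n}}f_n\to\phi_j\text{ in }L^2_\loc,\qquad M(f_n)\to\sum_jM(\phi_j).
\]
In that case, if $O_n^{N,R}$ is the complement of the union of the balls $\{|x-x_{j,n}|<R\}$, $j\le N$, then
\begin{equation}\label{eq:exhaust}
\lim_{N,R\to\infty}\limsup_{n\to\infty}\int_{O_n^{N,R}}|f_n|^2=0.
\end{equation}

\begin{prop}\label{prop:split}
Every bounded sequence of $W$ has a subsequence which splits. If $(f_n)$ splits into $(\phi_j)$, then:
\begin{enumerate}
\item[(a)] $\cJ(f_n)\to\sum_j\cJ(\phi_j)$, $\sum_jE_+(\phi_j)\le\liminf E_+(f_n)$ and $\sum_jE(\phi_j)\le\liminf E(f_n)$;
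\item[(b)] for every $s$, $(\Phi_sf_n)$ splits into $(\Phi_s\phi_j)$ with the same centres, and for all $N$ and $S$,
\[
\lim_{n\to\infty}\sup_{|s|\le S}\Big\|\Phi_sf_n-\sum_{j\le N}(\Phi_s\phi_j)(\cdot-x_{j,n})\Big\|_{L^2}^2=\sum_{j>N}M(\phi_j).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $M(f_n)\to m$ and $M(f_n)\le L$. List cubes $D_{z_{1,n}},D_{z_{2,n}},\dots$ by non-increasing mass of $f_n$. Each cube other than the first $I$ carries a mass at most $L/I$. By Lemma \ref{lem:ent}, for $I>L$ their total mass is at most $C_0/\ln(I/L)$.

After a diagonal extraction, each sequence $z_{i,n}-z_{i',n}$ is either eventually constant or tends to infinity. The first case defines an equivalence relation on the indices. Take one sequence of centres in each class, extract limits in $L^2_\loc$, and keep the non-zero ones, denoted by $\phi_j$. The centres diverge from each other, so $\sum M(\phi_j)\le m$. The first $I$ cubes stay at bounded distance from finitely many of the centres, so $\sum M(\phi_j)\ge m-C_0/\ln(I/L)$. Letting $I\to\infty$ shows that the sequence splits.

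For (a), note that $\tau_{x_{j,n}}f_n\to\phi_j$ weakly in $H^1$ and strongly in $L^q_\loc$. So the integrals defining $\cJ$ and $E_-$ converge on each ball. Their contributions on $O_n^{N,R}$ are small, by \eqref{eq:exhaust}, the $H^1$ bound and interpolation. Thus $\cJ(f_n)\to\sum\cJ(\phi_j)$ and $E_-(f_n)\to\sum E_-(\phi_j)$. Lower semi-continuity on disjoint balls gives the inequality for $E_+$, hence for $E$.

For (b), let $s_n\to s$. By Lemma \ref{lem:cont} and conservation of mass, $(\Phi_{s_n}f_n)$ splits into $(\Phi_s\phi_j)$ with the same centres. We expand the squared norm at time $s_n$. By weak convergence and the divergence of the centres, it tends to $\lim M(f_n)-\sum_{j\le N}M(\phi_j)$. As $(s_n)$ is arbitrary, the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norad}]
If $u(t_n)$ splits into $(U_j(0))$, then $u$ resolves along $(t_n)$ into $(U_j)$ by (b). The converse follows from Definition \ref{def:res} at $s=0$. It remains to apply Proposition \ref{prop:split} and \eqref{eq:lsi}.
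\end{proof}

\subsection{Configurations}

Fix a bounded subset of $W$. Let $K$ be the closure in $L^2_\loc$ of the set of all $\tau_x\Phi_tf$, with $f$ in this subset and $(t,x)\in\R^{1+d}$. With the topology of $L^2_\loc$, $K$ is a compact metric space. It is bounded in $W$, and invariant under translations and, by Lemma \ref{lem:cont}, under the flow. Let $\mathcal M$ be the Polish space of finite Borel measures on $K\times\R^d$ with the narrow topology.

For $f\in K$ and $\eps\ge0$, let $\Pi_\eps(f)\in\mathcal M$ be the image of $|f(x)|^2\dd x$ under $x\mapsto(\tau_xf,\eps x)$, and let $\pi(f)$ be its first marginal. Note that $\pi(\tau_xf)=\pi(f)$. A \emph{configuration} is a finite measure of the form
\[
\xi=\sum_j\pi(\phi_j)\otimes\delta_{y_j},\qquad\phi_j\in K\setminus\{0\},\quad y_j\in\R^d.
\]
If $H(g,y)\ge0$ is Borel and invariant under translations of $g$, then
\begin{equation}\label{eq:sum}
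\int H\dd\xi=\sum_jM(\phi_j)\,H(\phi_j,y_j).
\end{equation}
Taking for $H$ the indicator function of $\{\tau_x\phi,\ x\in\R^d\}\times\{y\}$ shows that $\xi$ determines the pairs $(\phi_j,y_j)$, up to order and translations of the $\phi_j$. We may therefore define $\xi^s=\sum_j\pi(\Phi_s\phi_j)\otimes\delta_{y_j}$.

\begin{lem}\label{lem:code}
Let $f_n\in K$ and $0\le\eps_n\to0$. Then $\Pi_{\eps_n}(f_n)$ converges to $\xi$ in $\mathcal M$ if and only if $\xi$ is a configuration $\sum_j\pi(\phi_j)\otimes\delta_{y_j}$ and $(f_n)$ splits into $(\phi_j)$ with centres such that $\eps_nx_{j,n}\to y_j$.
\end{lem}

\begin{proof}
Assume such a splitting, and let $H$ be bounded and continuous. In the integral $\int H(\tau_xf_n,\eps_nx)|f_n|^2\dd x$, the contribution of $\{|x-x_{j,n}|<R\}$ tends to $\int_{|x|<R}H(\tau_x\phi_j,y_j)|\phi_j|^2\dd x$. The rest is small by \eqref{eq:exhaust}. Hence $\Pi_{\eps_n}(f_n)\to\xi$.

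Conversely, assume this convergence. Every subsequence of $(f_n)$ has a further subsequence which splits. Each profile has positive mass and the measures are tight, so $\eps_nx_{j,n}$ is bounded for each $j$, and we may assume that it converges. By the first part, $\xi$ is the corresponding configuration. In particular, the profiles and the $y_j$ do not depend on the subsequence, up to order and translations. Consequently, for every $N$,
\[
\eta_{N,n}=\inf_{x_1,\dots,x_N}\Big[\sum_{j\le N}\big(\operatorname{dist}_K(\tau_{x_j}f_n,\phi_j)+|\eps_nx_j-y_j|\big)+\sum_{j<k\le N}|x_j-x_k|^{-1}\Big]
\]
tends to $0$ along the whole sequence. Let $N_n$ tend to the number of profiles so slowly that $\eta_{N_n,n}\to0$, and take almost minimizing points as centres. The convergence of the total masses gives $M(f_n)\to\sum M(\phi_j)$.
\end{proof}

Finally, let $Y$ be the quotient of $K$ by translations, with the distance $\inf_x\|f-\tau_xg\|_{L^2}$. It is a separable metric space, and we write $[f]$ for the class of $f$. By Theorem \ref{th:cauchy}, $\Phi$ induces a continuous flow on $Y$.

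\section{Resolution into localized structures}\label{sec:A}

Theorem \ref{th:A} follows from a statement about sequences.

\begin{prop}\label{prop:A}
Let $(f_n)$ be bounded in $W$ and $S_n\to\infty$. After extraction, there are $s_n\in[-S_n,S_n]$ such that $(\Phi_{s_n}f_n)$ splits into initial data of localized structures.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:A}]
For (i), take $f_n=u(2n)$ and $S_n=n$, and use Proposition \ref{prop:split}(b). If (ii) failed for some $L$ and $\eps$, there would be solutions $u_n$, with $\|u_n(0)\|_W\le L$, and intervals $[T_n-n,T_n+n]$ containing no suitable time. This contradicts Propositions \ref{prop:A} and \ref{prop:split}(b), applied to $f_n=u_n(T_n)$ and $S_n=n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
We use Lemma \ref{lem:code} with $\eps_n=0$, and regard configurations as measures on $K$. The set
\[
\Omega=\bigcap_{i\ge1}\overline{\{\pi(\Phi_sf_n),\ n\ge i,\ |s|\le S_n/i\}}
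\]
is compact and non-empty. Its elements are configurations. By Lemma \ref{lem:code}, it suffices to find one of them whose profiles all generate localized structures.

By Proposition \ref{prop:split}(b), $\Omega$ is invariant under $\xi\mapsto\xi^s$. This has the following consequence. Let $\xi=\sum_j\pi(\phi_j)\in\Omega$, and let $(s_k)$ be a real sequence such that each $(\Phi_{s_k}\phi_j)_k$ splits, into $(\psi_{j,l})_l$ say. The measure $\pi(\Phi_{s_k}\phi_j)$ has total mass $M(\phi_j)$, which is summable in $j$. So we can pass to the limit term by term:
\begin{equation}\label{eq:closed}
\sum_{j,l}\pi(\psi_{j,l})=\lim_{k\to\infty}\xi^{s_k}\in\Omega.
\end{equation}

\emph{Step 1: compactness in $L^2$.} The function $M$ is bounded and lower semi-continuous on $K$. Hence $\xi\mapsto\int M\dd\xi=\sum_jM(\phi_j)^2$ is lower semi-continuous, and has a minimizer $\xi=\sum_j\pi(\phi_j)$ in $\Omega$. Take any sequence $(s_k)$. After a diagonal extraction, we are in the situation of \eqref{eq:closed}. Then
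\[
\sum_lM(\psi_{j,l})=M(\phi_j)\ \text{ for all }j,\qquad\sum_{j,l}M(\psi_{j,l})^2\ge\sum_jM(\phi_j)^2.
\]
This is possible only if there is exactly one profile for each $j$. In that case $[\Phi_{s_k}\phi_j]$ converges in $Y$. Therefore the orbit of each $[\phi_j]$ has a compact closure $Y_j$ in $Y$.

\emph{Step 2: recurrence.} Consider the product flow on the compact metrizable space $\prod_jY_j$. The closure of the orbit of $([\phi_j])_j$ contains a minimal non-empty closed invariant set. Let $([\psi_j])_j$ be a point of this set. By \eqref{eq:closed}, $\sum_j\pi(\psi_j)\in\Omega$. The projection $Y_j'$ of the minimal set on $Y_j$ is again minimal, and it contains $[\psi_j]$. Points of compact minimal sets are uniformly recurrent (Birkhoff's theorem, see \cite[Chapter 1]{Fur}). So $U_j(s)=\Phi_s\psi_j$ satisfies (L2).

\emph{Step 3: compactness in $W$.} By Lemma \ref{lem:Wconv}, the sets $\{E\le c\}\cap Y_j'$ are closed. They are also invariant, so $E$ is constant on $Y_j'$ by minimality. By Lemma \ref{lem:Wconv} again, every sequence $U_j(s_k)$ has a subsequence which, after translations, converges in $W$ to a non-zero limit. Choose $x(s)$ such that the mass of $U_j(s)$ in the unit ball centred at $x(s)$ is at least half of its supremum over unit balls. The above translations then stay at bounded distance from $x(s_k)$. Hence $\{\tau_{x(s)}U_j(s),\ s\in\R\}$ is relatively compact in $W$, which is (L1).
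\end{proof}

\section{Almost monotonicity}\label{sec:mono}

In this section and the next one, $u\ne0$ is a fixed solution and $X=(t,x)$. Let $\ell$ be a smooth function on $[1,\infty)\times\R^d$ whose derivatives of positive order are bounded, and set
\[
Q_\ell(t)=\int\big(\partial_t\ell\,\rho+\nabla\ell\cdot J\big)\dd x.
\]
By \eqref{eq:laws}, $Q_\ell$ is of class $\mathcal C^1$ and, with $\zeta=(u,-i\nabla u)\in\mathbb C^{1+d}$,
\begin{equation}\label{eq:virial}
Q_\ell'=\int(D^2_{t,x}\ell)\,\zeta\cdot\overline\zeta-\lambda\int\Delta\ell\,\rho-\frac14\int\Delta^2\ell\,\rho.
\end{equation}
The first term is non-negative when $\ell$ is convex in $(t,x)$.

We write $Q$ for the functional associated with $\ell=|X|=t\langle x/t\rangle$. Let $B(y)$ be the Hessian matrix of $\langle y\rangle$. It satisfies $\langle y\rangle^{-3}I_d\le B(y)\le I_d$ and $B(y)y\cdot y\le1$. Then \eqref{eq:virial} reads
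\begin{equation}\label{eq:Z}
Q'(t)=\frac{Z(t)}t+O(t^{-3}),\qquad Z(t)=\|\Gamma(t)\|_{L^2}^2-\lambda\int\Tr B\Big(\frac xt\Big)\rho,
\end{equation}
where $\Gamma(t)=B(x/t)^{1/2}(\nabla-ix/t)u(t)$. In particular,
\begin{equation}\label{eq:Qbd}
|Q(t)|+|Z(t)|+t|Q'(t)|\le C_0\qquad\text{for }t\ge1.
\end{equation}
The two terms of $Z$ are of the same order. Nevertheless, $Q$ is almost increasing.

\begin{prop}[Almost monotonicity]\label{prop:mono}
For all $T\ge2$, we have $Q(2T)-Q(T)\ge-C_0/\ln T$.
\end{prop}

Before the proof, we show how it yields the exceptional set of Theorem \ref{th:B}.

\begin{cor}\label{cor:exc}
Let $\sigma_k=Q(2^{k+1})-Q(2^k)$ and $\mathcal E=\{k\ge2,\ |\sigma_k|>1/\ln k\}$. Then $\#(\mathcal E\cap[0,n])\le C_0(\ln n)^2$ for $n\ge2$, and $\sigma_k\to0$ as $k\to\infty$ outside $\mathcal E$.
\end{cor}

\begin{proof}
The partial sums of $(\sigma_k)$ are bounded by \eqref{eq:Qbd}, and $\sigma_k\ge-C_0/k$. Hence $\sum_{k=1}^n|\sigma_k|\le C_0\ln n$. Each $k\in\mathcal E\cap[0,n]$ contributes at least $1/\ln n$ to this sum.
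\end{proof}

\subsection{Weights adapted to the solution}

For $\omega$ in the unit sphere $\mathbb S^d\subset\R^{1+d}$, set
\[
c(X,\omega)=|X|-\omega\cdot X=\frac{|X|}2\Big|\omega-\frac X{|X|}\Big|^2\ge0.
\]
For $0<b\le1$ and a probability measure $\alpha$ on $\mathbb S^d$, define
\[
\ell_{\alpha,b}(X)=\frac1b\ln\int e^{b\,\omega\cdot X}\alpha(\mathrm d\omega),\qquad
h_\alpha(b,t)=b\int\big(|X|-\ell_{\alpha,b}(X)\big)\rho(t,x)\dd x\in[0,\infty],
\]
and $h(b,t)=\inf_\alpha h_\alpha(b,t)$. Let $\alpha_X$ be the probability measure proportional to $e^{-bc(X,\omega)}\alpha(\mathrm d\omega)$. The derivatives of $\ell_{\alpha,b}$ of order $k\ge1$ are $b^{k-1}$ times the cumulants of order $k$ of $\alpha_X$. So they are bounded by $C_kb^{k-1}$, and $\ell_{\alpha,b}$ is convex.

\begin{lem}\label{lem:h}
For $t\ge1$ and $0<b\le1$, we have $0\le h(b,t)\le C_0$, and the infimum is attained. Any minimizer $\alpha$ satisfies
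\begin{equation}\label{eq:key}
\int\Delta\ell_{\alpha,b}\,\rho(t)\dd x\le\frac4t\Big(h(b,t)-h\big(\tfrac b2,t\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
We have $h_\alpha(b,t)=\int\eta_X(b)\rho\dd x$, where $\eta_X(b)=-\ln\int e^{-bc(X,\omega)}\alpha(\mathrm d\omega)\ge0$. For each $X$, $\eta_X(b)$ is continuous in $\alpha$. By Fatou's lemma, $h_\alpha(b,t)$ is lower semi-continuous on the compact set of probability measures on $\mathbb S^d$, so a minimizer exists.

For the upper bound, let $p_z=p_z(u(t))$, $M=M(u)$ and $\omega_z=(t,z)/|(t,z)|$, and take $\alpha=M^{-1}\sum_zp_z\delta_{\omega_z}$. The function $c(\cdot,\omega_z)$ is $2$-Lipschitz and vanishes at $(t,z)$. Hence $\eta_X(b)\le Cb+\ln(M/p_z)$ for $x\in D_z$, and Lemma \ref{lem:ent} gives $h(b,t)\le C_0$.

Now let $\alpha$ be a minimizer. The variance of $\alpha_X$ is at most its second moment about $X/|X|$, so
\[
\Delta\ell_{\alpha,b}(X)\le b\int\Big|\omega-\frac X{|X|}\Big|^2\alpha_X(\mathrm d\omega)=\frac{2b}{|X|}\int c(X,\omega)\,\alpha_X(\mathrm d\omega)=\frac{2b}{|X|}\,\eta_X'(b).
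\]
Since $\eta_X$ is concave, $\frac b2\eta_X'(b)\le\eta_X(b)-\eta_X(\frac b2)$. Integrating against $\rho$ and using $|X|\ge t$, we bound the left-hand side of \eqref{eq:key} by $\frac4t(h_\alpha(b,t)-h_\alpha(\frac b2,t))$. Finally, $h_\alpha(b,t)=h(b,t)$ and $h_\alpha(\frac b2,t)\ge h(\frac b2,t)$.
\end{proof}

We have no control on the time dependence of the minimizer. None is needed, because a supremum preserves lower bounds on second derivatives.

\begin{lem}\label{lem:conv}
For $0<b\le1$, the function $h(b,\cdot)$ is continuous on $(1,\infty)$ and, in the sense of distributions,
\begin{equation}\label{eq:conv}
Q'(t)\ge\frac1b\,\partial_t^2h(b,t)-\frac{4\lambda}t\Big(h(b,t)-h\big(\tfrac b2,t\big)\Big)-C_0b^3.
\end{equation}
\end{lem}

\begin{proof}
Fix $\alpha$, and write $\ell=\ell_{\alpha,b}$. The function $|X|-\ell$ is non-negative and Lipschitz. Test the first identity of \eqref{eq:laws} against $R\arctan((|X|-\ell)/R)$, integrate in time and let $R\to\infty$. By monotone and dominated convergence, either $h_\alpha(b,\cdot)\equiv\infty$, or it is finite and $\partial_th_\alpha=b(Q-Q_\ell)$. We only consider measures $\alpha$ of the second kind.

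Let $P$ be a primitive of $Q$ and $\Psi_\alpha=P-h_\alpha(b,\cdot)/b$. Then $\Psi_\alpha'=Q_\ell$. By \eqref{eq:virial} and the convexity of $\ell$,
\begin{equation}\label{eq:Psi}
\Psi_\alpha''\ge-\lambda\int\Delta\ell\,\rho-C_0b^3\ge-C_0,
\end{equation}
uniformly in $\alpha$. Hence the finite function $\Psi=\sup_\alpha\Psi_\alpha=P-h(b,\cdot)/b$ is semi-convex. It is therefore continuous, and $\Psi''$ is a measure with non-negative singular part. At almost every $t$, the density of its absolutely continuous part is the limit of the symmetric second difference quotients of $\Psi$.

At such a time $t$, take a minimizer $\alpha$. Then $\Psi\ge\Psi_\alpha$ with equality at $t$, so the density is at least $\Psi_\alpha''(t)$. We conclude with \eqref{eq:Psi} and \eqref{eq:key}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mono}}

By \eqref{eq:Qbd}, we may assume that $T$ is large. We average \eqref{eq:conv} over the powers $b$ of $2$ which lie in $[T^{-3/4},T^{-1/2}]$. There are at least $\frac14\ln T$ of them. The differences $h(b,t)-h(\frac b2,t)$ form a telescopic sum, which is at most $C_0$ by Lemma \ref{lem:h}. Thus, on $(T,2T)$,
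\[
Q'\ge g''-\frac{C_0}{T\ln T}-C_0T^{-3/2},
\]
where $g$ is the average of the functions $h(b,\cdot)/b$, so that $0\le g\le C_0T^{3/4}$.

Take $\chi\in\mathcal C_c^\infty(T,2T)$ with $0\le\chi\le1$, $\chi=1$ on $[T+T^{7/8},2T-T^{7/8}]$ and $\int|\chi''|\le CT^{-7/8}$. Then
\[
\int\chi\,Q'\dd t\ge-C_0T^{-1/8}-\frac{C_0}{\ln T}-C_0T^{-1/2}.
\]
By \eqref{eq:Qbd}, $\int_T^{2T}(1-\chi)|Q'|\dd t\le C_0T^{-1/8}$. The proposition follows. \qed

\begin{rem}\label{rem:sharp}
The rate $1/\ln T$ is optimal on bounded subsets of $W$. For $d=1$, there are solutions $u=a(t)\exp\big(-\frac{x^2}{2r^2}+i\frac{\dot r}r\frac{x^2}2\big)$ of any mass $m$, where $\ddot r=r^{-3}-2\lambda/r$ (see \cite{Fer0}). Fix $\Lambda$ large, and take $r(T)=\Lambda T$, $\dot r(T)=\Lambda$ and $m=1/\ln T$. These solutions are bounded in $W$ as $T\to\infty$. On $[T,2T]$ we have $r=\Lambda t+O(T/\Lambda)$ and $\dot r=\Lambda+O(1/\Lambda)$. Hence $\|\Gamma\|_{L^2}^2\le Cm\Lambda^{-2}$, whereas $\int B(x/t)\rho\ge m/(C\Lambda)$. By \eqref{eq:Z}, $Q(2T)-Q(T)\le-c/\ln T$ for some $c>0$ and all large $T$.
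\end{rem}

\section{Resolution at typical times}\label{sec:B}

We now prove Theorem \ref{th:B}, with the set $\mathcal E$ of Corollary \ref{cor:exc}. Let $T_n=2^{k_n}$, where $k_n\to\infty$ and $k_n\notin\mathcal E$. We extract subsequences without changing notation. The space $K$ is the one generated by $u(0)$.

\subsection{The invariant measure}

The map $t\mapsto\Pi(t)=\Pi_{1/t}(u(t))$ is continuous from $[1,\infty)$ to $\mathcal M$, and the second marginal of $\Pi(t)$ is $\mu_t$. Test the first identity of \eqref{eq:laws} on $[0,t]$ against a time-independent cut-off at radius $Rt$. This gives
\[
\mu_t(\{|y|>R\})\le\int_{|x|>R/2}|u(0)|^2+\frac{C_0}R\qquad\text{for }t\ge1.
\]
By Prokhorov's theorem, $\{\Pi(t),\ t\ge1\}$ is relatively compact in $\mathcal M$.

Let $t_n$ have law $\dd t/(t\ln2)$ on $[T_n,2T_n]$. After extraction, the pairs $(t_n/T_n,\Pi(t_n))$ converge in law. By Skorokhod's representation theorem, applied to these pairs, we may realize the $t_n$ on one probability space in such a way that $\Pi(t_n)$ converges almost surely. By Lemma \ref{lem:code}, the limit is a random configuration
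\[
\xi=\sum_j\pi(\phi_j)\otimes\delta_{y_j},
\]
and $u(t_n)$ splits into $(\phi_j)$ with $x_{j,n}/t_n\to y_j$. Thus $u$ resolves along $(t_n)$ into the solutions $U_j(s)=\Phi_s\phi_j$.

Let $\nu=\EE\,\xi$. It is a finite measure on $K\times\R^d$ which does not charge $\{0\}\times\R^d$. The set $K$ is closed in $W$, so it is Polish for the topologies of both $W$ and $L^2_\loc$. By the Lusin--Souslin theorem, these topologies have the same Borel sets. Set $\kappa(g)=1+\|\nabla g\|_{L^2}^2/M(g)$. By \eqref{eq:sum} and Proposition \ref{prop:split}(a),
\begin{equation}\label{eq:kappa}
\int\kappa\dd\nu=\EE\sum_j\|\phi_j\|_{H^1}^2\le C_0.
\end{equation}

\begin{lem}\label{lem:inv}
Let $H(g,y)$ be Borel, invariant under translations of $g$, and non-negative or $\nu$-integrable. Then $\int H(\Phi_sg,y)\dd\nu=\int H\dd\nu$ for all $s\in\R$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:split}(b) and Lemma \ref{lem:code}, $\Pi(t_n+s)\to\xi^s$ almost surely. The total variation distance between the laws of $t_n+s$ and $t_n$ tends to $0$. So $\xi^s$ and $\xi$ have the same law. By \eqref{eq:sum} and conservation of mass, $\int H(\Phi_sg,y)\dd\xi=\int H\dd\xi^s$ for $H\ge0$. We take expectations.
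\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}(ii)]
By Lemma \ref{lem:inv}, the image $\overline\nu$ of $\nu$ in $Y$ is invariant under the flow. Since $Y$ is separable, Poincaré's theorem shows that $\overline\nu$-almost every point is recurrent in both time directions. By conservation of energy and Lemma \ref{lem:Wconv}, the recurrence holds in $W$. This is (S2).

Finite measures on Polish spaces are tight. So there is an increasing sequence of sets $\mathcal C_i\subset K$, compact in $W$, whose images $[\mathcal C_i]$ in $Y$ satisfy $\overline\nu(Y\setminus[\mathcal C_i])\to0$. By Birkhoff's ergodic theorem, almost every orbit spends an asymptotic proportion $\theta_i$ of its time outside $[\mathcal C_i]$, and $\int\theta_i\dd\overline\nu=\overline\nu(Y\setminus[\mathcal C_i])$. As $\theta_i$ is non-increasing in $i$, it tends to $0$ almost everywhere. This is (S1).

The functions $g$ which do not generate a statistically localized structure are thus contained in a translation invariant Borel set which is $\nu$-negligible. Almost surely this set is $\xi$-negligible, and then by \eqref{eq:sum} it contains none of the $\phi_j$.
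\end{proof}

\subsection{Virial identity for the profiles}

For $g\ne0$, consider the symmetric matrix
\[
\Theta(g)=\frac1{M(g)}\Re\int\nabla g\otimes\nabla\overline g-v(g)\otimes v(g)-\lambda I_d,\qquad|\Theta(g)|\le C\kappa(g).
\]
It vanishes for Gaussons. For our profiles, it vanishes on average.

\begin{lem}\label{lem:theta}
We have $\int B(y):\Theta(g)\dd\nu=0$.
\end{lem}

\begin{proof}
Let $A$ be a constant symmetric matrix, and let $a\in\mathcal C_c^\infty(\R^d)$ equal $\frac12Ax\cdot x$ near $0$. For $R\ge1$, set $a_R=R^2a(\cdot/R)$ and
\[
V_R(g)=\frac1{M(g)^2}\iint\nabla a_R(x-x')\cdot J(x)\,\rho(x')\dd x\dd x',
\]
where $\rho$ and $J$ now refer to $g$. By \eqref{eq:laws}, $\frac{\mathrm d}{\mathrm ds}V_R(\Phi_sg)=\dot V_R(\Phi_sg)$, with
\begin{align*}
M(g)^2\,\dot V_R(g)={}&\iint\nabla^2a_R(x-x'):\big[\Re(\nabla g\otimes\nabla\overline g)(x)\rho(x')-J(x)\otimes J(x')\big]\\
&-\iint\Big(\lambda\Delta a_R+\frac14\Delta^2a_R\Big)(x-x')\,\rho(x)\rho(x').
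\end{align*}
Both $V_R$ and $\dot V_R$ are translation invariant. Moreover $|V_R|\le C_aR\kappa$ and $|\dot V_R|\le C_a\kappa$, and $\dot V_R(g)\to A:\Theta(g)$ as $R\to\infty$.

Let $\gamma$ be a bounded Borel function on $\R^d$. By \eqref{eq:kappa}, Lemma \ref{lem:inv} and Fubini's theorem,
\[
0=\int\gamma(y)\big(V_R(\Phi_1g)-V_R(g)\big)\dd\nu=\int_0^1\!\!\int\gamma(y)\dot V_R(\Phi_sg)\dd\nu\dd s=\int\gamma(y)\dot V_R(g)\dd\nu.
\]
Dominated convergence gives $\int\gamma(y)\,A:\Theta(g)\dd\nu=0$. We conclude by expanding $B(y)$ in a basis of symmetric matrices.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:B}}

\emph{Step 1: the velocities.} Almost surely, for each $j$,
\[
\tau_{x_{j,n}}\Gamma(t_n)\rightharpoonup\gamma_j:=B(y_j)^{1/2}(\nabla-iy_j)\phi_j\quad\text{in }L^2.
\]
The centres diverge from each other, so $\liminf\|\Gamma(t_n)\|_{L^2}^2\ge\sum_j\|\gamma_j\|_{L^2}^2$. The second term of $Z(t_n)$ converges, since $\Tr B$ is bounded and continuous. Hence
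\[
\liminf_{n\to\infty}Z(t_n)\ge Z_\infty:=\sum_j\Big(\|\gamma_j\|_{L^2}^2-\lambda M(\phi_j)\Tr B(y_j)\Big),\qquad|Z_\infty|\le C_0.
\]
Expanding the squares and using \eqref{eq:sum}, we find
\[
Z_\infty=\int\Big[B(y):\Theta(g)+\big|B(y)^{1/2}(v(g)-y)\big|^2\Big]\dd\xi.
\]
By Lemma \ref{lem:theta},
\begin{equation}\label{eq:EZ}
\EE Z_\infty=\int\big|B(y)^{1/2}(v(g)-y)\big|^2\dd\nu\ge0.
\end{equation}
On the other hand, \eqref{eq:Z} and Corollary \ref{cor:exc} give $\EE Z(t_n)=\sigma_{k_n}/\ln2+o(1)\to0$. The negative part of $Z(t_n)-Z_\infty$ is bounded and tends to $0$ almost surely. Therefore
\[
0\le\EE|Z(t_n)-Z_\infty|=\EE\big(Z(t_n)-Z_\infty\big)+o(1)=-\EE Z_\infty+o(1).
\]
It follows that $\EE Z_\infty=0$ and that $\EE|Z(t_n)-Z_\infty|\to0$. Since $B$ is positive definite, \eqref{eq:EZ} shows that almost surely $y_j=v(\phi_j)$ for all $j$. This is the first claim in (iii).

\emph{Step 2: convergence in $H^1$.} After a further extraction, $Z(t_n)\to Z_\infty$ almost surely, that is, $\|\Gamma(t_n)\|_{L^2}^2\to\sum_j\|\gamma_j\|_{L^2}^2$. Consequently,
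\[
\Big\|\Gamma(t_n)-\sum_{j\le N}\gamma_j(\cdot-x_{j,n})\Big\|_{L^2}^2\longrightarrow\sum_{j>N}\|\gamma_j\|_{L^2}^2.
\]
The functions $B(y)^{1/2}$ and $B(y)^{1/2}y$ are bounded and continuous. By dominated convergence, we may thus replace $\gamma_j(\cdot-x_{j,n})$ by $B(x/t_n)^{1/2}(\nabla-ix/t_n)[\phi_j(\cdot-x_{j,n})]$. We obtain
\[
\lim_{N\to\infty}\lim_{n\to\infty}\big\|B(x/t_n)^{1/2}(\nabla-ix/t_n)\,r_n^N(0)\big\|_{L^2}=0.
\]
On $\{|x|<Rt_n\}$, we have $B(x/t_n)\ge\langle R\rangle^{-3}I_d$ and $|x/t_n|\le R$. Together with the convergence in $L^2$, this proves (iv).

\emph{Step 3: the velocity distribution.} For $\varphi\in\mathcal C_c^\infty(\R^d)$, \eqref{eq:laws} shows that
\[
A_\varphi(t):=t\frac{\mathrm d}{\mathrm dt}\int\varphi\dd\mu_t=\int\nabla\varphi\Big(\frac xt\Big)\cdot\Big(J-\frac xt\rho\Big)\dd x,
\]
which is bounded. Arguing as for the momentum in Proposition \ref{prop:split}(a), and using Step 1, we get almost surely
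\[
A_\varphi(t_n)\longrightarrow\sum_jM(\phi_j)\,\nabla\varphi(y_j)\cdot\big(v(\phi_j)-y_j\big)=0.
\]
Hence the total variation of $t\mapsto\int\varphi\dd\mu_t$ on $I_n$, which equals $(\ln2)\,\EE|A_\varphi(t_n)|$, tends to $0$. After a last extraction, $\mu_{T_n}$ converges to some $\mu$. As the $\mu_t$ are tight, (i) follows. In particular, $\mu=\lim\mu_{t_n}$ is almost surely the second marginal $\sum_jM(\phi_j)\delta_{y_j}$ of $\xi$. This completes (iii), and the proof of Theorem \ref{th:B}. \qed

\section{Infinite multi-Gaussons}\label{sec:C}

We prove Theorem \ref{th:C}. The interactions are estimated by means of the inequality
\begin{equation}\label{eq:inter}
|F(z+z')-F(z)-F(z')|\le C\sqrt{|z||z'|},\qquad z,z'\in\mathbb C.
\end{equation}
Both sides are symmetric and positively homogeneous of degree $1$, so we may assume that $|z'|\le|z|=1$. Then \eqref{eq:inter} holds because $F(0)=0$ and $F$ is $\frac12$-Hölder continuous on bounded sets.

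\emph{Step 1: the positions.} Write $G_j=G_{m_j,v_j,x_j}$. We choose the $x_k$ inductively so that, for all $t\ge0$,
\begin{equation}\label{eq:pos}
\sum_{j<k}\int|G_j||G_k|=\sum_{j<k}\sqrt{m_jm_k}\;e^{-\frac\lambda2|x_k-x_j+t(v_k-v_j)|^2}\le4^{-k}e^{-6\lambda t}.
\end{equation}
Our assumptions provide a unit vector $e_k$ which is not a negative multiple of any $v_k-v_j$, $j<k$. Then there is $c_k>0$ such that $|Le_k+t(v_k-v_j)|\ge c_k(L+t)$ for all $L,t\ge0$ and $j<k$. Since $(L+t)^2\ge L^2+2Lt$, the point $x_k=Le_k$ is suitable for $L$ large.

Let $R_N=\sum_{j\le N}G_j$ and $m=\sum_jm_j$. By \eqref{eq:pos}, $R_N(t)$ converges in $L^2$ to some $R(t)$, uniformly for $t\ge0$, and $\|R(t)\|_{L^2}^2\to m$ as $t\to\infty$. Apply \eqref{eq:inter} with $z=R_{k-1}$ and $z'=G_k$, and sum over $k$. We get, uniformly in $N$,
\begin{equation}\label{eq:source}
\Big\|F(R_N)-\sum_{j\le N}F(G_j)\Big\|_{L^2}\le Ce^{-3\lambda t}.
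\end{equation}

\emph{Step 2: the approximate solutions.} For fixed $N$, the Gaussons separate as $t\to\infty$. Writing $|R_N|^2\ln|R_N|^2=\overline{R_N}F(R_N)$ and using \eqref{eq:source}, we see that $M(R_N(t))\to\sum_{j\le N}m_j$ and $E(R_N(t))\to\sum_{j\le N}E(G_j)$. Choose $T_N\ge N$ so large that both errors are at most $1/N$ at time $T_N$. Let $u_N$ be the solution with $u_N(T_N)=R_N(T_N)$. By \eqref{eq:adm}, $(u_N(0))$ is bounded in $W$.

The $L^2$ energy inequality of \cite[Section 2.2]{Fer} states that $w=u_N-R_N$ satisfies
\[
\Big|\frac{\mathrm d}{\mathrm dt}\|w\|_{L^2}\Big|\le2\lambda\|w\|_{L^2}+\lambda\Big\|F(R_N)-\sum_{j\le N}F(G_j)\Big\|_{L^2}.
\]
Integrating backward from $T_N$ yields $\|w(t)\|_{L^2}\le Ce^{-3\lambda t}$ on $[0,T_N]$.

\emph{Step 3: the limit.} Along a subsequence, $u_N(0)$ converges in $L^2_\loc$ to the initial data of a solution $u$. By Lemma \ref{lem:cont}, $\|u(t)-R(t)\|_{L^2}\le Ce^{-3\lambda t}$ for all $t\ge0$. In particular, $\mu_t\to\sum_jm_j\delta_{v_j}$ and $M(u)=m=\lim M(u_N)$. So $u_N(0)\to u(0)$ in $L^2$, and Lemma \ref{lem:Wconv} gives $E(u)\le\sum_jE(G_j)$. Finally, along some sequence of times, $u(t_n)$ splits into the functions $G_j(0)$ multiplied by constant phases. Proposition \ref{prop:split}(a) gives the reverse inequality. As $E(G_j)=e(m_j)+\frac12m_j|v_j|^2$, the proof is complete. \qed

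\appendix

\section{Proof of Lemma \ref{lem:laws}}\label{app}

Let $w\in L^\infty(\R,H^1)$ solve $i\partial_tw+\frac12\Delta w=-f$, with $f\in L^2_\loc(\R^{1+d})$. Then
\begin{align*}
\partial_t|w|^2+\dv\Im(\overline w\nabla w)&=-2\Im(\overline wf),\\
\partial_t\Im(\overline w\nabla w)+\dv\Re(\nabla w\otimes\nabla\overline w)-\frac14\nabla\Delta|w|^2&=\nabla\Re(\overline wf)-2\Re(\overline f\,\nabla w).
\end{align*}
For smooth functions, this is a direct computation. In general, we convolve the equation with a compactly supported mollifier. The regularizations of $w$, $\nabla w$ and $f$ converge in $L^2_\loc$, so every product converges in $L^1_\loc$.

For a solution $u$, the function $f=\lambda F(u)$ is in $L^2_\loc$, because $|F(z)|\le C(1+|z|^{q/2})$. Then $\Im(\overline uf)=0$ and $\Re(\overline uf)=\lambda\rho\ln\rho$. The function $|z|^2(\ln|z|^2-1)$ is of class $\mathcal C^1$ with gradient $2F(z)$, so the chain rule gives $2\Re(\overline f\,\nabla u)=\lambda\nabla(\rho\ln\rho-\rho)$. This proves \eqref{eq:laws}. For the difference of two solutions, we use the first identity and the inequality
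\[
\big|\Im\big((F(z)-F(z'))(\overline z-\overline{z'})\big)\big|\le2|z-z'|^2
\]
of \cite[Lemme 1.1.1]{CH}. \qed

\end{document}
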